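\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem*{unnumberedquestion}{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Col}{\mathrm{Col}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{The Erd\H{o}s--Rado theorem up to the Milner--Rado bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it } \newline
{\it 2020 MSC.} 03E02, 03E35, 03E55.\newline
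{\it Key words and phrases.} Ramsey theory, ordinal partition relation, Milner--Rado paradox, closed ideal, supercompact cardinal, Mahlo cardinal.}

\begin{abstract}
The pairs from $\kappa^+$ can always be colored with countably many colors so that no homogeneous set has order type $\kappa^\omega$. We show that this bound is attained: relative to large cardinals, it is consistent that an inaccessible $\kappa$ satisfies $\kappa^+\to(\alpha)^2_\theta$ for all $\alpha<\kappa^\omega$ and all $\theta<\kappa$. We also show that collapsing a Mahlo cardinal extends the Baumgartner--Hajnal--Todorcevic theorem to infinitely many colors, and that collapsing a measurable cardinal gives $\omega_2\to(\omega_1+n)^2_\omega$ for all finite $n$.
\end{abstract}
\maketitle

The principal uncountable counterpart of Ramsey's theorem is due to Erd\H{o}s and Rado \cite{ER}. For an infinite cardinal $\kappa=\kappa^{<\kappa}$ it reads
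\[\tag{$*$}\kappa^+\to(\kappa+1)^2_\theta\quad\text{for every }\theta<\kappa.\]
Here $\lambda\to(\alpha)^2_\theta$ means that each coloring $c:[\lambda]^2\to\theta$ is constant on the pairs from some set of \emph{order type} $\alpha$. Such a set is called homogeneous, or $i$-homogeneous if its color is $i$. Sums, products and powers in the goal $\alpha$ are those of ordinal arithmetic.

A homogeneous set of size $\kappa^+$ cannot be demanded, and it is an old problem to decide how much of the interval between $\kappa+1$ and $\kappa^+$ can be. We recall the following; see \cite{HL} for a survey.
\begin{enumerate}
\item For finitely many colors, $(*)$ is far from optimal. Let $k<\omega$.
\begin{enumerate}
\item Baumgartner and Hajnal \cite{BH} proved $\omega_1\to(\alpha)^2_k$ for all $\alpha<\omega_1$.
\item Baumgartner, Hajnal and Todorcevic \cite{BHT} proved $(2^{<\kappa})^+\to(\kappa+\zeta)^2_k$ for regular uncountable $\kappa$ and $2^{|\zeta|}<\kappa$.
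\item For measurable $\kappa$, Foreman and Hajnal \cite{FH} proved $\kappa^+\to(\alpha)^2_k$ for all $\alpha$ below an ordinal much larger than $\kappa^\omega$.
\end{enumerate}
\item For infinitely many colors much less has been established.
\begin{enumerate}
\item The Milner--Rado paradox \cite{MR} implies $\kappa^+\not\to(\kappa^\omega)^2_\omega$.
\item In the constructible universe even $\omega_2\to(\omega_1+2)^2_\omega$ fails \cite{Reb}.
\item Shelah \cite{Sh} proved $(2^{<\kappa})^+\to(\kappa+\zeta)^2_\theta$ when $\kappa$ is regular and there is a strongly compact $\sigma$ with $\zeta,\theta<\sigma<\kappa$. This is the strongest published extension of $(*)$ to infinitely many colors that we know of. Its goals lie below $\kappa\cdot2$.
\end{enumerate}
\item One may instead ask for less than a complete subgraph. Bergfalk, Hru\v{s}\'ak and Shelah \cite{BHS} proposed to look for highly connected monochromatic subgraphs. Hru\v{s}\'ak, Shelah and Zhang \cite{HSZ} showed that every coloring $[\omega_2]^2\to\omega$ has one of size $\aleph_2$, provided $\omega_2$ carries a suitable ideal with a $\sigma$-closed dense family of positive sets.
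\end{enumerate}
We will see that ideals of the kind used in (3) also have strong consequences for the classical arrow. They allow us to close the gap between (2a) and (2c).

\begin{unnumberedquestion}
How large can $\alpha$ be in a relation $\kappa^+\to(\alpha)^2_\theta$ with $\theta$ infinite?
\end{unnumberedquestion}

\begin{maintheorem}
Suppose that $\kappa$ is supercompact and that there is a measurable cardinal above $\kappa$. Then in some forcing extension $\kappa$ is supercompact and, for every infinite $\theta<\kappa$,
\[\kappa^+\to(\alpha)^2_\theta\quad\text{if and only if}\quad\alpha<\kappa^\omega.\]
\end{maintheorem}

Simpler forms of the argument need no largeness of $\kappa$, and we present them first. Theorem \ref{mahlo} shows that (1b) can hold for infinitely many colors with no strongly compact cardinal; an instance is $\omega_3\to(\omega_2+\zeta)^2_\omega$ for all countable $\zeta$. Theorem \ref{omega2} obtains the relation in (2b) from a measurable cardinal.

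\section{Main results}

Throughout, $\kappa$ is a regular uncountable cardinal and $\theta$ is an infinite cardinal. A set is \emph{small} if it has size less than $\kappa$. A poset is \emph{$\kappa$-closed} if its descending sequences of length less than $\kappa$ have lower bounds. Given a coloring $c$, we put
\[N_i(x)=\{y>x: c(x,y)=i\}.\]
We begin with the upper bound.

\begin{observation}\label{upper}
$\kappa^+\not\to(\kappa^\omega)^2_\omega$.
\end{observation}

\begin{proof}
By \cite{MR}, each $y<\kappa^+$ is the union of sets $X^y_n$, $n<\omega$, where $X^y_n$ has order type at most $\kappa^n$. For $x<y$ let $c(x,y)$ be the least $n$ with $x\in X_n^y$. An $n$-homogeneous set then has order type at most $\kappa^n+1$.
\end{proof}

\begin{definition}
A \emph{closed ideal} on $\kappa^+$ is a proper, normal, $\kappa^+$-complete ideal $J$ containing the bounded sets, such that $\mathcal P(\kappa^+)/J$ has a $\kappa$-closed dense subset.
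\end{definition}

Sets in $J$ are \emph{null}, and the others are \emph{positive}. Given a closed ideal, we write $\bD$ for the family of all sets whose classes belong to a fixed $\kappa$-closed dense subset of the quotient. Every positive set contains a member of $\bD$. By the completeness of $J$, the family $\bD$ is $\kappa$-closed under actual inclusion. We use the following standard result, which goes back to Laver and to Galvin, Jech and Magidor \cite{GJM}; see also \cite{For}.

\begin{theorem}\label{ideal}
If $\lambda>\kappa$ is measurable, then the Levy collapse $\Col(\kappa,{<}\lambda)$ forces that there is a closed ideal on $\kappa^+$.
\end{theorem}

The difficulty in extending $(*)$ is this. A homogeneous set of type $\kappa$ has one color inside it, and may be joined to most later vertices in another. Our remedy is to postpone the choice of the first color until the second is known. For this we need vertices at which every relevant color remains possible, and the following lemma supplies them. It plays the role of Shelah's stabilization of the set of colors in \cite{Sh}.

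\begin{lemma}\label{stable}
Let $2^\theta<\kappa$ and let $\bQ$ be a nonempty $\kappa$-closed poset. Suppose we are given a set $\cV$, nonempty sets $\cV(q)\subseteq\cV$, and sets $\Pi(v,q)\subseteq\theta$ for $v\in\cV$ and $q\in\bQ$, such that
\[q'\le q\quad\text{implies}\quad \cV(q')\subseteq\cV(q)\ \text{ and }\ \Pi(v,q')\subseteq\Pi(v,q).\]
Then there are $q^*\in\bQ$ and $W\subseteq\theta$ such that for every $q\le q^*$ some $v\in\cV(q)$ satisfies
\[\Pi(v,q)=\Pi(v,q^*)=W.\]
\end{lemma}

\begin{proof}
Suppose not. Let $\langle W_\nu:\nu<2^\theta\rangle$ list each subset of $\theta$ cofinally often. Choose a descending sequence $\langle q_\nu:\nu<2^\theta\rangle$ so that no $v\in\cV(q_{\nu+1})$ has $\Pi(v,q_{\nu+1})=\Pi(v,q_\nu)=W_\nu$. Let $q$ be a lower bound and take $v\in\cV(q)$. The sets $\Pi(v,q_\nu)$ decrease and $\mathrm{cf}(2^\theta)>\theta$, so they are eventually equal to some $W$. A sufficiently large $\nu$ with $W_\nu=W$ gives a contradiction.
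\end{proof}

\begin{definition}
Let $c$ be a coloring and $W$ a nonempty set of colors. A \emph{$W$-tree of height $\mu$} is a family of vertices $\langle x_t:t\in W^{<\mu}\rangle$ such that $x_t\in N_i(x_s)$ whenever $s^\frown i\subseteq t$. A set $Z\subseteq W^{<\mu}$ is \emph{somewhere dense} if for some $s$, every extension of $s$ has an extension in $Z$.
\end{definition}

\begin{observation}\label{dense}
Let $\langle x_t:t\in W^{<\kappa}\rangle$ be a $W$-tree.
\begin{enumerate}
\item If $W^{<\kappa}$ is covered by fewer than $\kappa$ sets, one of them is somewhere dense.
\item If $Z$ is somewhere dense and $i\in W$, then $\{x_t:t\in Z\}$ contains an $i$-homogeneous set of order type $\kappa$.
\end{enumerate}
\end{observation}

\begin{proof}
If (1) failed, successive extensions would produce a node outside every set of the cover. For (2), choose $t_\nu\in Z$ for $\nu<\kappa$ so that ${t_\nu}^\frown i\subseteq t_{\nu'}$ whenever $\nu<\nu'$.
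\end{proof}

Our first application needs only a trace of a closed ideal. The last paragraph of its proof adapts an idea of \cite{Sh}: there strong compactness provides a small set with a partition property, and here a short $W$-tree does.

\begin{theorem}\label{mahlo}
Let $\lambda>\kappa$ be a Mahlo cardinal. Then $\Col(\kappa,{<}\lambda)$ forces
\[\kappa^+\to(\kappa+\zeta)^2_\theta\quad\text{whenever}\quad 2^{\theta+|\zeta|}<\kappa.\]
\end{theorem}

\begin{proof}
Let $\dot c$ name a coloring $[\lambda]^2\to\theta$, let $G$ be generic, and put $c=\dot c^G$. Take a large regular $\chi$. As $\lambda$ is Mahlo, there is an $M\prec H(\chi)$ containing $\kappa,\lambda,\theta,\dot c$ with $M\cap V_\lambda=V_\gamma$ for an inaccessible $\gamma$. Let $G_\gamma=G\cap\Col(\kappa,{<}\gamma)$ and $V_1=V[G_\gamma]$. In $V_1$ we have $\kappa^{<\kappa}=\kappa$ and $\gamma=\kappa^+$, and the remainder $\mathbb R=\Col(\kappa,[\gamma,\lambda))$ is $\kappa$-closed.

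By the $\lambda$-chain condition, each antichain in $M$ is contained in $V_\gamma$. Hence $c\restriction[\gamma]^2$ is determined by $G_\gamma$, and $M[G']\cap\lambda=\gamma$ for every generic $G'$. We will find the homogeneous set in $V_1$, where we now work.

For $x,\eta<\gamma$ and $r\in\mathbb R$ put
\begin{align*}
\Pi(x,r)&=\{i<\theta:\text{some }r'\le r\text{ forces }\dot c(x,\gamma)=i\},\\
\cV(r,\eta)&=\{y\in[\eta,\gamma):c(x,y)\in\Pi(x,r)\text{ for all }x<\eta\}.
\end{align*}
Each $\cV(r,\eta)$ is nonempty. Indeed, by the $\gamma$-chain condition the sequence $\langle\Pi(x,r):x<\eta\rangle$ has a $\Col(\kappa,{<}\gamma)$-name in $V_\gamma\subseteq M$. Let $G'$ be a generic filter extending $G_\gamma$ and containing $r$. In $V[G']$ the ordinal $y=\gamma$ satisfies $\dot c^{G'}(x,y)\in\Pi(x,r)$ for all $x<\eta$. By the elementarity of $M[G']$ so does some $y\in[\eta,\gamma)$, and $\dot c^{G'}$ agrees with $c$ below $\gamma$.

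Apply Lemma \ref{stable} to the pairs $(r,\eta)$, ordered by strengthening $r$ and increasing $\eta$. We obtain $(r^*,\eta^*)$ and a set $W$, which is necessarily nonempty.

Given $\eta\ge\eta^*$ and an infinite cardinal $\mu\le\kappa$, build $(r_t,\eta_t,x_t)$ for $t\in W^{<\mu}$ as follows. Start with $(r^*,\eta)$, and take lower bounds at nodes of limit length. At each $t$ choose $x_t\in\cV(r_t,\eta_t)$ with $\Pi(x_t,r_t)=\Pi(x_t,r^*)=W$. For $i\in W$ choose $r_{t^\frown i}\le r_t$ forcing $\dot c(x_t,\gamma)=i$, and put $\eta_{t^\frown i}=x_t+1$. The result is a $W$-tree of height $\mu$ contained in $\cV(r^*,\eta)$.

Let $\sigma=\theta+|\zeta|$, so that $\sigma^+<\kappa$. Use this construction twice. First build a $W$-tree $\langle x_t:t\in W^{<\kappa}\rangle$. It is bounded by some $\eta<\gamma$. Then build a $W$-tree $\langle y_s:s\in W^{<\sigma^+}\rangle$ inside $\cV(r^*,\eta)$. For all $t$ and $s$ we have
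\[c(x_t,y_s)\in\Pi(x_t,r^*)=W.\]

Fix $t$, and define $u:\sigma^+\to W$ by $u(\nu)=c(x_t,y_{u\restriction\nu})$. Some value $i_t$ is taken $\sigma^+$ times. Its first $\zeta$ occurrences give an $i_t$-homogeneous set $Y_t\subseteq N_{i_t}(x_t)$ of type $\zeta$ within the second tree. There are at most $2^\sigma<\kappa$ possibilities for $(i_t,Y_t)$, so one pair $(i,Y)$ occurs on a somewhere dense set $Z$. Take an $i$-homogeneous $X\subseteq\{x_t:t\in Z\}$ of type $\kappa$. Then $X\cup Y$ is as required.
\end{proof}

\begin{corollary}\label{global}
Relative to a proper class of Mahlo cardinals, it is consistent with GCH that $\kappa^+\to(\kappa+\zeta)^2_\theta$ holds for every regular $\kappa$ and all $\theta,\zeta$ with $2^{\theta+|\zeta|}<\kappa$.
\end{corollary}

\begin{proof}
Iterate through the ordinals, taking inverse limits at limit stages. At each stage let $\kappa$ be the least regular uncountable cardinal of the current model which has not been treated, and force with $\Col(\kappa,{<}\lambda)$ for the least Mahlo $\lambda>\kappa$. This gives the relations at $\kappa$, as well as $2^{<\kappa}=\kappa$. The rest of the iteration is $\kappa^+$-closed.

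Such forcing preserves the relations. Given a condition and a name for a coloring, decide all its values along a descending sequence of length $\kappa^+$ below the condition. The coloring so determined has a homogeneous set of type $\kappa+\zeta$. That set is bounded, so some member of the sequence forces it to be homogeneous.
\end{proof}

When $\kappa=\omega_1$ and $\theta=\omega$, the counting in Lemma \ref{stable} and Theorem \ref{mahlo} breaks down. A closed ideal compensates for this. We combine it with end-extensions of countable models, a device familiar from the strong forms of Chang's conjecture (see \cite{Tod}).

\begin{theorem}\label{omega2}
Assume CH and that there is a closed ideal on $\omega_2$. Then $\omega_2\to(\omega_1+n)^2_\omega$ for every $n<\omega$. In particular this holds after forcing with $\Col(\omega_1,{<}\lambda)$, for $\lambda$ measurable.
\end{theorem}

\begin{proof}
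Fix $c:[\omega_2]^2\to\omega$. Shrinking $\omega$ times within $\bD$, find $B\in\bD$ such that each color which is omitted by some positive subset of $B$ is omitted by $B$. Let $W$ be the set of colors occurring in $B$.

For a positive $A\subseteq B$, call $x\in A$ a \emph{pivot} of $A$ if $A\cap N_i(x)$ is positive for every $i\in W$. Pivots exist. Otherwise, for some $i\in W$, the set of $x\in A$ with $A\cap N_i(x)$ null would be positive. Removing from it the diagonal union of these null sets would leave a positive set omitting $i$.

Let $T=W^{<\omega_1}$. Choose sets $B_t\subseteq B$ in $\bD$, decreasing along $T$, and pivots $x_t$ of $B_t$, so that $B_{t^\frown i}\subseteq N_i(x_t)$. Then $\langle x_t:t\in T\rangle$ is a $W$-tree. By CH it is bounded; fix $A_0\subseteq B$ in $\bD$ lying above it.

Take a countable $M_0\prec H(\chi)$ containing all these objects. Let $u\in T$ be the union of a filter on $T\cap M_0$ which is generic over $M_0$. Thus every proper initial segment of $u$ belongs to $M_0$. A countable $M\prec H(\chi)$ is \emph{good} if $M_0\subseteq M$ and each dense open subset of $T$ in $M$ contains a proper initial segment of $u$.

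A \emph{position} is a pair $(M,A)$ with $M$ good, $A\in\bD\cap M$ and $A\subseteq A_0$. It is extended by enlarging $M$ and shrinking $A$. A color $i$ is \emph{available} at $(M,A)$ if there are a pivot $y$ of $A$ with $c(x_u,y)=i$ and a good $M'\supseteq M\cup\{y\}$.

\begin{claim}
There are a position and an $i\in W$ which is available at all its extensions.
\end{claim}

\begin{proof}
Let $(M,A)$ be a position, and let $F\in M$ map $\omega_2$ to dense open subsets of $T$. As $|T|=\aleph_1$ and the ideal is $\omega_2$-complete, the set
\[\{s\in T:\{y\in A:s\in F(y)\}\text{ is positive}\}\]
is dense open, and it lies in $M$. So there are an extension $(M,A')$ and an $s\subsetneq u$ with $s\in F(y)$ for all $y\in A'$. Say that such an extension \emph{secures} $F$.

If the claim fails, bookkeeping gives successively stronger positions $(M_k,A_k)$, $k<\omega$, such that each color in $W$ is unavailable at one of them, and each such $F$ in $\bigcup_kM_k$ is secured by one of them. The set $\bigcap_kA_k$ is positive. Let $y$ be a pivot of it, and hence of every $A_k$. Put
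\[M'=\{F(y):F\in\textstyle\bigcup_kM_k\text{ is a function on }\omega_2\}.\]
This is an elementary submodel of $H(\chi)$ containing $y$ and including every $M_k$. Each dense open set in $M'$ has the form $F(y)$ for a secured $F$, so $M'$ is good. But then $c(x_u,y)\in W$ is available at every $(M_k,A_k)$, a contradiction.
\end{proof}

Start from the position in the claim, and repeat the following step $n$ times. At $(M,A)$ take $y$ and $M'$ witnessing that $i$ is available, and pass to a position $(M',A')$ with $A'\subseteq A\cap N_i(y)$. The points chosen form an $i$-homogeneous set $Y\subseteq N_i(x_u)$ of size $n$ which belongs to a good model. So does
\[Z=\{t\in T:Y\subseteq N_i(x_t)\}.\]
If $Z$ were not somewhere dense, the nodes with no extension in $Z$ would form a dense open set. By goodness one of them would be an initial segment of $u$, although $u\in Z$. Hence $Z$ is somewhere dense, and Observation \ref{dense}(2) completes the proof.
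\end{proof}

We come to the result from which the Main Theorem follows.

\begin{theorem}\label{main}
Suppose that
\begin{enumerate}
\item[(a)] $\kappa$ is strongly compact,
\item[(b)] $\kappa$ remains measurable after adding a Cohen subset of $\kappa$, and
\item[(c)] there is a closed ideal on $\kappa^+$.
\end{enumerate}
Then $\kappa^+\to(\kappa^n)^2_\theta$ for all $n<\omega$ and $\theta<\kappa$.
\end{theorem}

Until the end of its proof we assume (a)--(c), write $\lambda=\kappa^+$, and fix $c:[\lambda]^2\to\theta$. Note that $\kappa^{<\kappa}=\kappa$ and $2^\theta<\kappa$.

The plan is to iterate the construction of a tree, with whole trees of one rank serving as the vertices of the next. The blocks of the homogeneous set cannot be finished one after another; they have to grow together. The next definition says what a block must be able to do for the blocks above and below it.

\begin{definition}\label{scheme}
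Let $i<\theta$, $\beta<\lambda$ and $\cE\subseteq\mathcal P(\lambda)$. An \emph{$(i,\beta)$-scheme over $\cE$} is a possibly empty poset $\bP$ of size at most $\kappa$, in which each $p$ is assigned an increasing partial function $h_p$ from $\beta$ to $\lambda$ and sets $S_p,A_p\subseteq\lambda$, subject to the following requirements.
\begin{enumerate}
\item[(S1)] $\ran(h_p)$ is an $i$-homogeneous subset of $S_p$, and $A_p\subseteq N_i(x)$ for each $x\in\ran(h_p)$.
\item[(S2)] If $q\le p$ then $h_q\supseteq h_p$, $S_q\subseteq S_p$ and $A_q\subseteq A_p$.
\item[(S3)] Each descending sequence $\langle p^\eta:\eta<\delta\rangle$ of limit length $\delta<\kappa$ has a lower bound $q$ with $A_q=\bigcap_{\eta<\delta}A_{p^\eta}$.
\item[(S4)] For each $p$, each $\xi<\beta$ and each small $Y\subseteq A_p$, there is a $q\le p$ with $\xi\in\dom(h_q)$ and $Y\subseteq A_q$.
\item[(S5)] Each $p$ has a small set $R_p\subseteq S_p$ such that whenever $R_p\subseteq E\in\cE$, there is a $q\le p$ with $S_q\subseteq E$ and $A_q=A_p$.
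\end{enumerate}
\end{definition}

The function $h_p$ approximates a homogeneous set of type $\beta$. All present and future points of that set lie in $S_p$, while $A_p$ consists of vertices which may still be placed above it. By (S4) the set can grow without losing a given few of those vertices. By (S5) it can obey a constraint $E$ imposed from below, as long as the constraint spares $R_p$.

\begin{definition}
Let $B\subseteq\lambda$ and $\cE\subseteq\mathcal P(\lambda)$. A \emph{virtual vertex of rank $n$, in $B$ and over $\cE$}, consists of a partial function $f$ from $\lambda$ to $\theta$ and, for each $i<\theta$, an $(i,\kappa^n)$-scheme $\bP_i$ over $\cE$, such that
\begin{enumerate}
\item[(V1)] $S_p\subseteq B$ for every $p\in\bP_i$, and
\item[(V2)] each nonempty small $Y\subseteq f^{-1}(i)$ is contained in $A_p$ for some $p\in\bP_i$.
\end{enumerate}
\end{definition}

We think of $f(y)$ as the color of the edge from the virtual vertex to $y$. A virtual vertex remains one if $B$ is enlarged or $\cE$ is made smaller. Up to isomorphism the virtual vertices form a set.

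\begin{lemma}\label{induction}
For each $n<\omega$ there is a positive set $C_n$ with the following property. For every positive $B\subseteq C_n$ and every $\cE\subseteq\mathcal P(\lambda)$ of size at most $\kappa$, there is a virtual vertex of rank $n$, in $B$ and over $\cE$, whose function is defined almost everywhere on $C_n$.
\end{lemma}

\begin{proof}
For $n=0$ let $C_0=\lambda$. Take any $x\in B$ and let $f(y)=c(x,y)$ for $y>x$. Let $\bP_i$ have a single element $p$, with $h_p(0)=x$, $S_p=R_p=\{x\}$ and $A_p=N_i(x)$.

Suppose that $C_n$ is given. Consider the pairs $(B,\cE)$ with $B\in\bD$, $B\subseteq C_n$ and $|\cE|\le\kappa$, ordered by shrinking $B$ and enlarging $\cE$. They form a $\kappa$-closed poset. Let $\cV(B,\cE)$ consist of the virtual vertices of rank $n$, in $B$ and over $\cE$, which are defined almost everywhere on $C_n$. For a virtual vertex $v$ with function $f$ put
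\[\Pi(v,(B,\cE))=\{i<\theta:B\cap f^{-1}(i)\text{ is positive}\}.\]
Lemma \ref{stable} gives a pair $(C_{n+1},\cE^*)$ and a set $W$. Since we may always add $\cE^*$ to $\cE$, and since the ideal is $\lambda$-complete, we have:
\begin{enumerate}
\item[($\dagger$)] For each $B\subseteq C_{n+1}$ in $\bD$ and each $\cE$ of size at most $\kappa$ there is a virtual vertex of rank $n$, in $B$ and over $\cE$, such that $f(y)\in W$ for almost all $y\in C_{n+1}$, and $B\cap f^{-1}(i)$ is positive for every $i\in W$.
\end{enumerate}
Now fix a positive $B\subseteq C_{n+1}$ and a family $\cE$ of size at most $\kappa$. We construct the required virtual vertex of rank $n+1$ in three steps.

\medskip\noindent\emph{Step 1: a tree of virtual vertices.}
Let $T=\kappa^{<\kappa}$. By recursion we attach to each $t\in T$ a set $B_t\in\bD$, a family $\cE_t$ of size at most $\kappa$, and a virtual vertex $(f_t,\langle\bP^t_i:i<\theta\rangle)$ given by ($\dagger$) for $B_t$ and $\cE_t$.

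Start with $B_\emptyset\subseteq B$ and $\cE_\emptyset=\cE\cup\{\lambda\}$. At a node of limit length, let $B_t$ be a lower bound of the earlier sets and $\cE_t$ the union of the earlier families. Once the virtual vertex at $t$ is chosen, put
\[\cE_t^+=\cE_t\cup\{A_p:p\in\bP_i^t,\ i<\theta\}.\]
List as $\langle E_\xi:\xi<\kappa\rangle$, possibly with repetitions, the $E\in\cE_t^+$ for which $B_t\cap E$ is positive. Choose $B_{t^\frown\xi}\subseteq B_t\cap E_\xi$, and let $\cE_{t^\frown\xi}=\cE_t^+$.

For $t\in T$ and $i\in W$ choose a point $r_{t,i}\in B_t\cap f_t^{-1}(i)$ which avoids all null sets of the form $B_t\cap E$ with $E\in\cE_t^+$. This is possible, as there are at most $\kappa$ of them. Then
\[\tag{$\ddagger$}\text{if }r_{t,i}\in E\in\cE_t^+,\text{ then }B_{t'}\subseteq E\text{ for some immediate successor }t'\text{ of }t.\]

\medskip\noindent\emph{Step 2: the new function.}
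Let $D$ be the set of $y\in C_{n+1}$ such that $f_t(y)$ is defined and lies in $W$ for every $t\in T$. As $|T|=\kappa$, the set $C_{n+1}\setminus D$ is null.

Forcing with $T$ is equivalent to adding a Cohen subset of $\kappa$. Let $\dot b$ name the generic branch. By (b) we may let $\dot U$ name a nonprincipal $\kappa$-complete ultrafilter on $\kappa$. For $y\in D$ let $\dot g(y)$ name the value which $\langle f_{\dot b\restriction\nu}(y):\nu<\kappa\rangle$ takes on a set in $\dot U$. Put
\[G_{t,i}=\{y\in D:t\Vdash\dot g(y)=i\}.\]
These sets have the following property:
\[\tag{$**$}\text{if }Y\subseteq G_{s,i}\text{ is small and }t\supseteq s,\text{ then }Y\subseteq f_{t'}^{-1}(i)\text{ for some }t'\supseteq t.\]
Indeed, take a generic branch $b$ through $t$. By $\kappa$-completeness, $t'=b\restriction\nu$ is suitable for almost all $\nu$.

As $T$ is $\kappa$-closed, for each small $X\subseteq D$ there is a node $t(X)$ deciding $\dot g(y)$ for all $y\in X$. By (a) there is a fine $\kappa$-complete ultrafilter $\mathcal U$ on the set of small subsets of $D$. Define $f:D\to W$ by
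\[f(y)=i\quad\text{if and only if}\quad\{X:y\in G_{t(X),i}\}\in\mathcal U.\]
By the completeness of $\mathcal U$, each small subset of $f^{-1}(i)$ is contained in some $G_{s,i}$.

\medskip\noindent\emph{Step 3: the new schemes.}
For $i\notin W$ let $\bP_i$ be empty. For $i\in W$, an element of $\bP_i$ is a tuple
\[p=\big(s,\,t,\,\langle(t_\nu,p_\nu):\nu<\ell\rangle\big),\qquad\ell<\kappa,\]
such that
\begin{itemize}
\item $s\subseteq t$ are in $T$, and the $t_\nu$ form a strictly increasing sequence of proper initial segments of $t$;
\item $p_\nu\in\bP_i^{t_\nu}$ and $B_t\subseteq A_{p_\nu}$ for all $\nu<\ell$;
\item $S_{p_{\nu'}}\subseteq A_{p_\nu}$ for all $\nu<\nu'<\ell$.
\end{itemize}
We call the $p_\nu$ the \emph{blocks} of $p$, and $t$ its \emph{top}. An extension of $p$ has the same $s$, a top which extends $t$, and at least as many blocks. For $\nu<\ell$ it keeps the node $t_\nu$ and has a block $q_\nu\le p_\nu$. The nodes of any further blocks must extend $t$. Define
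\[h_p(\kappa^n\cdot\nu+\xi)=h_{p_\nu}(\xi),\qquad S_p=B_t\cup\bigcup_{\nu<\ell}S_{p_\nu},\qquad A_p=G_{s,i}\cap\bigcap_{\nu<\ell}A_{p_\nu}.\]

\begin{claim}
$\bP_i$ is an $(i,\kappa^{n+1})$-scheme over $\cE$.
\end{claim}

\begin{proof}
The size of $\bP_i$ is at most $\kappa^{<\kappa}=\kappa$. In what follows $p$ is written as above.

(S1) If $\nu<\nu'$ and $x\in\ran(h_{p_\nu})$, then
\[\ran(h_{p_{\nu'}})\subseteq S_{p_{\nu'}}\subseteq A_{p_\nu}\subseteq N_i(x).\]
So $h_p$ is increasing and has $i$-homogeneous range. The remaining assertions are inherited from the blocks.

(S2) A new block attached to a node $t'\supseteq t$ has its $S$-set inside $B_{t'}\subseteq B_t$, by (V1). The rest follows from (S2) for the old blocks.

(S3) Take the union of the tops and the supremum of the lengths. Each block is present along a tail of the given sequence; take for it a lower bound as in (S3). Its $A$-set is the intersection of its earlier $A$-sets. The $S$-sets of the later blocks, and the sets attached to the tops, only decrease. Hence the inclusions required of a condition persist, and the resulting lower bound has the right $A$-set.

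(S4) Fix a small $Y\subseteq A_p$. We describe two ways of extending $p$, both of which keep $Y$ inside the $A$-set.

\emph{Adding a block.} By ($**$) there is a $t_\ell\supseteq t$ with $Y\subseteq f_{t_\ell}^{-1}(i)$. The point $r_{t_\ell,i}$ also lies in $f_{t_\ell}^{-1}(i)$. By (V2) there is therefore a $p_\ell\in\bP_i^{t_\ell}$ with
\[Y\cup\{r_{t_\ell,i}\}\subseteq A_{p_\ell}.\]
Since $A_{p_\ell}\in\cE_{t_\ell}^+$, ($\ddagger$) gives an immediate successor $t'$ of $t_\ell$ with $B_{t'}\subseteq A_{p_\ell}$. Both $S_{p_\ell}$ and $B_{t'}$ are contained in $B_t$, and hence in $A_{p_\nu}$ for each $\nu<\ell$. So we may append $(t_\ell,p_\ell)$ and take $t'$ as the new top.

\emph{Enlarging a block.} Let $\nu<\ell$ and $\xi<\kappa^n$. The set
\[Y'=Y\cup\{r_{t,i}\}\cup\bigcup_{\nu<\nu'<\ell}R_{p_{\nu'}}\]
is a small subset of $A_{p_\nu}$. By (S4) for the block, there is a $q_\nu\le p_\nu$ with $\xi\in\dom(h_{q_\nu})$ and $Y'\subseteq E$, where $E=A_{q_\nu}$. Now $E\in\cE_{t_\nu}^+$, so $E$ belongs to $\cE_t$ and to $\cE_{t_{\nu'}}$ for $\nu<\nu'<\ell$. By (S5) we may extend each such $p_{\nu'}$ to a $q_{\nu'}$ with $S_{q_{\nu'}}\subseteq E$ and $A_{q_{\nu'}}=A_{p_{\nu'}}$. By ($\ddagger$) we may extend $t$ to a $t'$ with $B_{t'}\subseteq E$. Leave the blocks before $\nu$ as they are. The only $A$-set of a block that has changed is the $\nu$th, and we have restored all inclusions that involve it. So the result is a condition extending $p$.

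Every ordinal below $\kappa^{n+1}$ has the form $\kappa^n\cdot\nu+\xi$ with $\nu<\kappa$ and $\xi<\kappa^n$. To put it into the domain, add blocks until there is a $\nu$th one, using (S3) at limit stages, and then enlarge that block.

(S5) Let $R_p=\{r_{t,i}\}\cup\bigcup_{\nu<\ell}R_{p_\nu}$, a small subset of $S_p$. Suppose that $R_p\subseteq E\in\cE$. Then $E$ belongs to the family attached to every node. Apply (S5) to each block and ($\ddagger$) to the top. No $A$-set changes, so we get a condition $q\le p$ with $S_q\subseteq E$ and $A_q=A_p$.
\end{proof}

It remains to check that $(f,\langle\bP_i:i<\theta\rangle)$ is a virtual vertex in $B$. Requirement (V1) holds because every $S_p$ is contained in $B_\emptyset$. For (V2), let $Y\subseteq f^{-1}(i)$ be small and nonempty. Then $i\in W$, and by Step 2 we have $Y\subseteq G_{s,i}$ for some $s$. The condition $p=(s,s,\emptyset)$ has $A_p=G_{s,i}$. Finally, the domain $D$ of $f$ contains almost all of $C_{n+1}$.
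\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{induction} there is a virtual vertex of rank $n$ whose function is nonempty. By (V2) one of its schemes $\bP_i$ is nonempty. The ordinal $\kappa^n$ has cardinality at most $\kappa$. So by (S3), and by (S4) with $Y=\emptyset$, there is a descending sequence $\langle p^\eta:\eta<\kappa\rangle$ in $\bP_i$ such that $h=\bigcup_{\eta<\kappa}h_{p^\eta}$ is defined on all of $\kappa^n$. The range of $h$ is an $i$-homogeneous set of order type $\kappa^n$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\lambda>\kappa$ be measurable. By Laver's theorem \cite{Lav}, a forcing of size $\kappa$ makes the supercompactness of $\kappa$ indestructible by $\kappa$-directed closed forcing. This leaves $\lambda$ measurable. Now force with $\Col(\kappa,{<}\lambda)$. Both this forcing and its composition with the addition of a Cohen subset of $\kappa$ are $\kappa$-directed closed. Hence $\kappa$ is supercompact in the extension, and (a) and (b) of Theorem \ref{main} hold there. Theorem \ref{ideal} gives (c). Thus $\kappa^+\to(\alpha)^2_\theta$ for all $\alpha<\kappa^\omega$ and $\theta<\kappa$. The converse is Observation \ref{upper}.
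\end{proof}

\section{Main questions}

The order type in the Main Theorem is optimal, but we make no such claim for the hypotheses. Apart from cardinal arithmetic, the largeness of $\kappa$ was used only in Step 2 of Lemma \ref{induction}.

\begin{question}
What is the consistency strength of the existence of an uncountable $\kappa$ with $\kappa^+\to(\alpha)^2_\omega$ for all $\alpha<\kappa^\omega$? Can $\kappa$ be the least inaccessible cardinal?
\end{question}

The obstruction in Observation \ref{upper} comes from a partition of points, not of pairs. The Main Theorem says that when all goals are equal there need be no other obstruction. One may ask the same for unequal goals.

\begin{question}
Assume the hypotheses of Theorem \ref{main} and let $\theta<\kappa$. Does $\kappa^+\to(\alpha_i)^2_{i<\theta}$ hold whenever some $\beta<\kappa^+$ satisfies $\beta\to(\alpha_i)^1_{i<\theta}$?
\end{question}

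Lastly, at small cardinals our results give upper bounds on consistency strength which we have not shown to be exact.

\begin{question}
Are Mahlo cardinals needed for Corollary \ref{global}? What is the exact consistency strength of $\omega_2\to(\omega_1+2)^2_\omega$?
\end{question}

\end{document}
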